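\documentclass{amsart}
\usepackage{amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A gap theorem for intermediate Ricci curvature]{An optimal gap theorem for manifolds with\\ nonnegative intermediate Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^n,g)$, $n\ge 3$, be a complete Riemannian manifold with nonnegative sectional curvature, or only with $\Ric_{n-2}\ge 0$. We show that $M$ is flat as soon as its scalar curvature $s$ satisfies
$$\liminf_{r\to\infty}\ r^2\fint_{B(o,r)}s=0$$
at one point $o$. No volume growth or pointwise upper curvature bound is assumed.

This is the Riemannian counterpart of L. Ni's optimal gap theorem for K\"ahler manifolds. For $n\ge4$ it fails if $\Ric_{n-2}$ is replaced by $\Ric_{n-1}=\Ric$. The same method extends the Gromov--Ruh theorem to closed manifolds with almost nonnegative $\Ric_{n-2}$ and small average scalar curvature.
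\end{abstract}
\maketitle

\section{Introduction}

For $1\le k\le n-1$, a Riemannian manifold $(M^n,g)$ satisfies $\Ric_k\ge c$ if
$$\sec(v,e_1)+\dots+\sec(v,e_k)\ge c$$
whenever $v,e_1,\dots,e_k$ are orthonormal. The conditions $\Ric_k\ge0$ become weaker as $k$ grows, from $\sec\ge0$ at $k=1$ to $\Ric\ge0$ at $k=n-1$. When $n\ge4$ and $M\times\R$ has nonnegative isotropic curvature, that is, $M$ is weakly PIC1, one has $\Ric_2\ge0$.

A gap theorem says that nonnegative curvature cannot decay quickly without vanishing. The first ones, due to Mok--Siu--Yau \cite{msy}, Greene--Wu \cite{gw}, Eschenburg--Schroeder--Strake \cite{ess} and Drees \cite{dr}, assume pointwise decay. L. Ni \cite{ni} found the optimal statement in K\"ahler geometry: a complete K\"ahler manifold with nonnegative bisectional curvature is flat if
$$k(o,r):=r^2\fint_{B(o,r)}s$$
tends to $0$ as $r\to\infty$. Here $s$ is the scalar curvature and $\fint$ denotes the average. The problem of finding a Riemannian analogue was taken up by P.-Y. Chan and M.-C. Lee \cite{cl1,cl2}. We solve it in the following form, where $\omega_n$ is the volume of the unit ball in $\R^n$ and manifolds are assumed connected.

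\begin{thm}\label{gap}
Let $(M^n,g)$, $n\ge3$, be complete with $\Ric_{n-2}\ge0$. Let $o\in M$ and put $k_\infty=\liminf_{r\to\infty}k(o,r)$. If $k_\infty=0$, then $M$ is flat.

More generally, if $\tilde o$ is a lift of $o$ to the universal cover $\tilde M$, then
\begin{equation}\label{avr}
\vol B(\tilde o,\rho)\ \ge\ \big(1-C(n)\,k_\infty^{1/(n+1)}\big)\,\omega_n\rho^n\qquad\text{for all }\rho>0 .
\end{equation}
In particular $\tilde M$ is diffeomorphic to $\R^n$ if $k_\infty$ is smaller than a positive constant depending only on $n$.
\end{thm}

There is a companion statement for closed manifolds.

\begin{thm}\label{nil}
For $n\ge3$ there is $\eps(n)>0$ such that a closed Riemannian manifold $(M^n,g)$ with
$$\diam^2\cdot\Ric_{n-2}\ge-\eps(n),\qquad \diam^2\fint_M s\le\eps(n)$$
is diffeomorphic to an infranilmanifold.
\end{thm}

The closest earlier work is that of Chan and Lee, who use the Ricci flow. In \cite{cl1} they deduce flatness from $k(o,r)\to0$ when $M$ has Euclidean volume growth and is weakly PIC1 (or has $\sec\ge0$, if $n=3$). Without a volume assumption they treat nonnegative \emph{complex} sectional curvature, first under an integral smallness condition at all points and scales \cite{cl1}, and recently under the decay $k(o,r)\to0$ \cite{cl2}. In dimension three, Chan, Lee and M. Li \cite{cll} prove a gap theorem under $\Ric\ge0$. Theorem \ref{gap} does not contain that result, nor Ni's. For $n\ge4$ it is, to our knowledge, new already for $\sec\ge0$ and for weakly PIC1 manifolds.

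Theorem \ref{nil} extends the almost flat manifold theorem of Gromov \cite{gr} and Ruh \cite{ruh}. It also extends the version in \cite{cl1}, where the metric is almost PIC1 and $\int_0^{\diam}r\fint_{B(x,r)}|Rm|\,dr$ is small for every $x$. A different extension, in terms of $\|Rm\|_{L^{n/2}}$ and the Sobolev constant, is due to Chen--Wei--Ye \cite{cwy}.

For $n\ge4$ the index $n-2$ cannot be raised in either theorem, as is shown by the Ricci-flat products of the Eguchi--Hanson space with $\R^{n-4}$ and of a K3 surface with $T^{n-4}$. The decay rate is also optimal: a rounded two-dimensional cone of angle close to $2\pi$, multiplied by $\R^{n-2}$, has $\sec\ge0$ and arbitrarily small $k_\infty>0$. Finally, finiteness of $k_\infty$ does not give Euclidean volume growth. The Cheeger deformation of $\R^4$ along the Hopf action has $\sec\ge0$, finite $k_\infty$ and cubic volume growth.

The proof starts from the observation behind H. Seshadri's rigidity theorem for almost-Einstein manifolds \cite[Lemma 2.1]{se}, which goes back to Micallef--Wang \cite{mw}: under a suitable lower curvature bound, a trace of the curvature controls it from above. We apply this to the second variation of a geodesic. It bounds the Jacobian of the exponential map along a geodesic of Morse index one \emph{linearly} by an integral of the Ricci curvature (Lemma \ref{jac}). A linear bound can be averaged over the geodesic flow. Counting geodesics by the area formula, as Berger and Bott \cite{bb} do, we find that small average scalar curvature leaves many geodesics of index zero and few of index one. Hence the spaces of short paths have many components. Using Gromov's short homotopies \cite{gr,bk}, we assemble these components into a local cover of almost Euclidean volume (Lemma \ref{cov}). This disposes of collapsing, which is excluded in \cite{se} by an injectivity radius estimate.

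\section{Proof of Theorem \ref{gap}}

In this section $M^n$ is complete, $n\ge3$, and $\Ric_{n-2}\ge-\kappa$ with $\kappa\ge0$. Positive constants $c,C$ depend only on $n$. For $v\in TM$ let $R_v=R(\cdot,v)v$ be the Jacobi operator on $v^\perp$, and put
$$u(v)=\Ric(v,v)+2\kappa|v|^2 .$$

\begin{lem}\label{alg}
We have $u(v)\ge0$, and every eigenvalue of $R_v$ is at most $u(v)$.
\end{lem}

\begin{proof}
Let $|v|=1$ and let $\lambda_1,\dots,\lambda_{n-1}$ be the eigenvalues. The hypothesis gives $\Ric(v,v)-\lambda_j\ge-\kappa$ for each $j$, which proves the second claim. Summing over $j$ gives $\Ric(v,v)\ge-\frac{n-1}{n-2}\kappa\ge-2\kappa$.
\end{proof}

For $0\ne v\in T_pM$ let $\gamma_v(t)=\exp_p(tv)$, $0\le t\le1$. Write $i(v)$ for the Morse index of $\gamma_v$ with fixed endpoints, $J(v)=|\det d_v\exp_p|$, and
$$\tau(v)=\int_0^1t(1-t)\,u(\gamma_v'(t))\,dt .$$

\begin{lem}\label{jac}
If $\tau(v)<1$, then $i(v)=0$ and $J(v)\ge1-(n-1)\tau(v)$. If $i(v)=1$, then $J(v)\le e^{\kappa|v|^2/3}\,\tau(v)$.
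\end{lem}

\begin{proof}
In a parallel orthonormal frame, the Jacobi operator along $\gamma_v$ is a symmetric matrix $R(t)$. We regard it as a multiplication operator on $L^2([0,1],\R^{n-1})$. Let $G$ be the inverse of $-d^2/dt^2$ with Dirichlet conditions. It is positive and of trace class, and its kernel equals $t(1-t)$ on the diagonal. Let $\mu_j$ be the eigenvalues of the self-adjoint trace class operator $K=G^{1/2}RG^{1/2}$. The index form of $Y=G^{1/2}f$ is $\langle(1-K)f,f\rangle$, so
$$i(v)=\#\{j:\mu_j>1\}.$$

We shall use the Gelfand--Yaglom formula \cite{gy}
\begin{equation}\label{det}
J(v)=\prod_j|1-\mu_j|.
\end{equation}
Here is a derivation from the basic properties of Fredholm determinants \cite[Chapter 3]{si}. Put $(Wf)(t)=-\int_0^t(t-t')f(t')\,dt'$, $Bf=(Wf)(1)$, and $(A\xi)(t)=t\xi$ for $\xi\in\R^{n-1}$. Then $G=W-AB$. The Volterra operator $WR$ is of trace class and quasinilpotent, so $\det(1-WR)=1$. The function $Y=(1-WR)^{-1}A\xi$ is the Jacobi field with $Y(0)=0$ and $Y'(0)=\xi$, and $BRY=Y(1)-\xi$. Therefore
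$$\det(1-K)=\det(1-GR)=\det\big(1+BR(1-WR)^{-1}A\big)=\det\big(\xi\mapsto Y(1)\big),$$
which gives \eqref{det}.

By Lemma \ref{alg}, $K\le G^{1/2}uG^{1/2}$. The latter operator is the direct sum of $n-1$ copies of a nonnegative operator of trace $\tau=\tau(v)$. Consequently
\begin{equation}\label{eig}
\mu_j\le\tau\ \text{ for all }j,\qquad \sum_{\mu_j>0}\mu_j\le(n-1)\tau .
\end{equation}
Moreover $\sum_j\mu_j=\int_0^1t(1-t)\tr R(t)\,dt=\tau-\kappa|v|^2/3$.

If $\tau<1$, then all $\mu_j<1$ and $J(v)\ge\prod_{\mu_j>0}(1-\mu_j)\ge1-(n-1)\tau$. If $i(v)=1$, let $\mu_1$ be the only eigenvalue greater than $1$. For the others $0\le1-\mu_j\le e^{-\mu_j}$. Thus
$$J(v)\le(\mu_1-1)\exp\Big(-\sum_{j\ne1}\mu_j\Big)=(\mu_1-1)\,e^{\mu_1-\tau+\kappa|v|^2/3},$$
and $\mu_1\le\tau$ by \eqref{eig}.
\end{proof}

In the next three lemmas we assume that
\begin{equation}\label{small}
\kappa\le\theta,\qquad\fint_{B(o,25)}s\le\theta,\qquad 0<\theta\le\theta_0(n),
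\end{equation}
where $\theta_0(n)$ is sufficiently small, and we put $\eta=\theta^{1/(n+1)}\le\frac12$. Let $N_j(p,q;t)$ be the number of geodesics from $p$ to $q$ of index $j$ and length less than $t$.

\begin{lem}\label{count}
There is a point $p\in B(o,\eta)$ such that, for all $t\le24$,
$$\int_MN_0(p,q;t)\,dq\ge\omega_nt^n-C\eta,\qquad\int_MN_1(p,q;t)\,dq\le C\eta .$$
\end{lem}

\begin{proof}
Let $E(p)$ be the integral of $\tau$ over $\{v\in T_pM:|v|<24\}$. By the area formula, $\int_M N_j(p,q;t)\,dq$ is the integral of $J$ over $\{|v|<t,\ i(v)=j\}$. By Lemma \ref{jac}, $J\cdot1_{\{i=0\}}\ge1-(n-1)\tau$ everywhere, the right side being negative when $\tau\ge1$. Hence the first integral is at least $\omega_nt^n-(n-1)E(p)$. By the same lemma the second is at most $CE(p)$.

The geodesic flow preserves the Liouville measure on $TM$, and $u\ge0$. Therefore
$$\int_{B(o,\eta)}E(p)\,dp\le\int_{B(o,25)}\int_{|v|<24}u(v)\,dv\,dp=C\int_{B(o,25)}(s+2n\kappa)\le C\theta\vol B(o,25).$$
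The Bishop--Gromov inequality gives $\vol B(o,25)\le C\eta^{-n}\vol B(o,\eta)$. So $E(p)\le C\theta\eta^{-n}=C\eta$ for some $p\in B(o,\eta)$.
\end{proof}

Fix this point $p$. Paths will be piecewise smooth, $\sigma\sigma'$ is $\sigma$ followed by $\sigma'$, and $\bar\sigma$ is $\sigma$ reversed. We write $\sigma\sim_T\sigma'$ if the two paths are homotopic, with fixed endpoints, through paths of length less than $T$. The constant loop at $p$ is also denoted by $p$. For $t\le T$ let $b(p,q;t,T)$ be the number of $\sim_T$ classes that contain a path from $p$ to $q$ of length less than $t$.

After the usual replacement of paths by broken geodesics of constant speed, the $\sim_T$ classes are the components of the set of paths of energy less than $T^2$. Suppose that $q$ is a regular value of $\exp_p$, as almost every point is. Then Morse theory \cite[\S16]{mi} builds this set from finitely many cells, one for each geodesic. A cell of dimension $0$ creates a component, a cell of dimension $1$ joins at most two components, and the other cells do not affect the components. Omitting $p$ and $q$ from the notation, we obtain
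\begin{equation}\label{morse}
b(t,t)-b(t,T)\le N_1(T)-N_1(t),\qquad N_0(t)-N_1(T)\le b(t,T)\le N_0(t).
\end{equation}

The next lemma says that allowing somewhat longer homotopies creates no new identifications. The reason is that a single one would force very many geodesics of index one.

\begin{lem}\label{stab}
If $\sigma,\sigma'$ are paths from $p$ of length less than $3$ and $\sigma\sim_{20}\sigma'$, then $\sigma\sim_{11}\sigma'$.
\end{lem}

\begin{proof}
We first claim that a loop $\gamma$ at $p$ of length less than $6$ with $\gamma\sim_{23}p$ satisfies $\gamma\sim_8p$. Suppose not. Let $q$ be a regular value of $\exp_p$ and let $\alpha$ be any path from $p$ to $q$ of length less than $1$. Then $\gamma\alpha$ has length less than $7$, and $\gamma\alpha\sim_{24}\alpha$. However $\gamma\alpha\not\sim_7\alpha$, since otherwise
$$\gamma\sim_8\gamma\alpha\bar\alpha\sim_8\alpha\bar\alpha\sim_2p .$$
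Consider the natural map from $\sim_7$ classes to $\sim_{24}$ classes. We have shown that each class counted by $b(1,7)$ lies in a fibre with at least two elements. Hence $b(7,7)-b(7,24)\ge\frac12b(1,7)$, and \eqref{morse} gives
$$N_1(24)-N_1(7)\ge\tfrac12\big(N_0(1)-N_1(7)\big).$$
Thus $N_0(p,q;1)\le2N_1(p,q;24)$ for almost every $q$. Integrating in $q$ contradicts Lemma \ref{count} if $\theta_0$ is small. This proves the claim.

Now $\sigma\bar\sigma'\sim_{23}\sigma'\bar\sigma'\sim_6p$. By the claim $\sigma\bar\sigma'\sim_8p$, and so $\sigma\sim_9\sigma\bar\sigma'\sigma'\sim_{11}\sigma'$.
\end{proof}

\begin{lem}\label{cov}
There are a Riemannian manifold $X$, a local isometry $\pi:X\to M$ and a point $\hat o\in\pi^{-1}(o)$ with the following properties.
\begin{enumerate}
\item The closed ball of radius $2$ about $\hat o$ is compact.
\item $\vol B(\hat o,1)\ge(1-C\eta)\,\omega_n$.
\item Let $a\in B(\hat o,\frac12)$, and let $\sigma,\sigma'$ be paths from $\pi(a)$ of length less than $1$. Their lifts starting at $a$ have the same endpoint if and only if $\sigma\sim_{12}\sigma'$.
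\end{enumerate}
\end{lem}

\begin{proof}
Let $X$ be the set of paths from $p$ of length less than $3$, modulo $\sim_{11}$. Let $\pi$ be the endpoint map and $\hat p$ the class of the constant path. Suppose $\sigma$ has length $\ell<3$ and ends at $x$. On a strongly convex open ball $B$ about $x$ of radius less than $\min\{\frac12,3-\ell\}$, define a section of $\pi$ by $y\mapsto[\sigma\cdot xy]$, where $xy$ is the minimal geodesic.

Suppose two such sections, given by $(\sigma,B)$ and $(\sigma',B')$, agree at $y$. For every $z\in B\cap B'$ the segment $yz$ lies in both balls, and
$$\sigma\cdot xz\ \sim_5\ \sigma\cdot xy\cdot yz\ \sim_{12}\ \sigma'\cdot x'y\cdot yz\ \sim_5\ \sigma'\cdot x'z .$$
By Lemma \ref{stab} the sections agree at $z$. So two sections agree either on all of their common domain or nowhere. Their images are therefore the charts of a Hausdorff manifold structure on $X$ for which $\pi$ is a local diffeomorphism. We give $X$ the metric $\pi^*g$.

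Every path $\sigma$ from $p$ of length less than $3$ has the continuous lift $t\mapsto[\sigma|_{[0,t]}]$. Hence, for $t\le3$, the ball $B(\hat p,t)$ consists of the classes of paths of length less than $t$. Also $\exp_{\hat p}$ is defined on the open ball of radius $3$. By the proof of the Hopf--Rinow theorem, closed balls about $\hat p$ of radius less than $3$ are compact. Let $\hat o$ be the class of a minimal geodesic from $p$ to $o$. Then $d(\hat p,\hat o)<\eta\le\frac12$, and (1) follows. By \eqref{morse} and Lemma \ref{count},
$$\vol B(\hat o,1)\ge\vol B(\hat p,1-\eta)=\int_Mb(p,q;1-\eta,11)\,dq\ge\omega_n(1-\eta)^n-C\eta,$$
which gives (2).

For (3), write $a=[\alpha]$ with $\alpha$ of length less than $1$. The lifts end at $[\alpha\sigma]$ and $[\alpha\sigma']$. If these points coincide, then $\sigma\sim_3\bar\alpha\alpha\sigma\sim_{12}\bar\alpha\alpha\sigma'\sim_3\sigma'$. Conversely, $\sigma\sim_{12}\sigma'$ implies $\alpha\sigma\sim_{13}\alpha\sigma'$, and Lemma \ref{stab} applies.
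\end{proof}

We now prove Theorem \ref{gap}, so $\kappa=0$. By enlarging $C(n)$ we may assume $k_\infty<\theta_0$. Fix $\theta\in(k_\infty,\theta_0)$ and choose $r_i\to\infty$ with $k(o,25r_i)\le\theta$. The metrics $r_i^{-2}g$ satisfy \eqref{small}. Apply Lemma \ref{cov} to them and scale back, obtaining pointed manifolds $(X_i,\hat o_i)$ with $\Ric\ge0$.

Fix $\rho>0$. When $r_i>\rho$, properties (1) and (2) and the Bishop--Gromov inequality bound $\vol B(\hat o_i,\rho)$ from below, while (3) counts the points of this ball over each $q\in M$. The result is
$$(1-C\eta)\,\omega_n\rho^n\le\vol B(\hat o_i,\rho)=\int_Mb(o,q;\rho,12r_i)\,dq .$$
By \eqref{morse}, which holds for any base point, the integrand is almost everywhere bounded by the integrable function $N_0(o,q;\rho)$. Any two homotopic paths are $\sim_T$ equivalent for large $T$. So for almost every $q$ the integrand converges to the number of homotopy classes of paths from $o$ to $q$ of length less than $\rho$. This is the number of points of $B(\tilde o,\rho)$ over $q$. Dominated convergence gives
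$$\vol B(\tilde o,\rho)\ge\big(1-C\theta^{1/(n+1)}\big)\,\omega_n\rho^n,$$
and \eqref{avr} follows on letting $\theta$ decrease to $k_\infty$.

If $k_\infty=0$, equality holds in Bishop's inequality and $\tilde M$ is isometric to $\R^n$. The last assertion follows from \cite[Theorem A.1.11]{cc}: a complete $n$-manifold with $\Ric\ge0$ and asymptotic volume ratio sufficiently close to $1$, depending on $n$, is diffeomorphic to $\R^n$.
\hfill$\square$

\section{Proof of Theorem \ref{nil}}

Here Lemma \ref{cov} is available only up to a finite scale, and we must show that the short loops which open up in $X$ are nontrivial in $\pi_1(M)$. We do this by mapping $M$ to an almost flat manifold. Three known results will be used.

\smallskip
\noindent(A) Suppose that $B(x_i,R_i)$ are relatively compact balls in $n$-manifolds, with $R_i\to\infty$, $\Ric\ge-o(1)R_i^{-2}$ and $\vol B(x_i,R_i)/\omega_nR_i^n\to1$. Then they converge to $\R^n$ in the pointed Gromov--Hausdorff sense, and their volume measures converge to Lebesgue measure \cite{co,cc}. For large $i$, each ball $B(x,r)$ with $x\in B(x_i,10)$ and $r\le1$ is contractible in $B(x,2r)$ (\cite{pe}, \cite[Appendix 1]{cc}).

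\smallskip
\noindent(B) There is $\iota=\iota(n)\in(0,1)$ such that, in a closed $n$-manifold with $|\sec|\le1$ and sufficiently small diameter (depending on $n$), no nonconstant geodesic loop of length less than $\iota$ is null-homotopic. This is the injectivity radius bound for universal covers of almost flat manifolds; see \cite{gr,bk} and \cite[Theorem 1.3]{cfg}.

\smallskip
\noindent(C) Given $v>0$, a closed $n$-manifold with $\Ric\ge-(n-1)$, with $\vol B(\tilde o,1)\ge v$ in the universal cover, and with sufficiently small diameter (depending on $n$ and $v$) is diffeomorphic to an infranilmanifold \cite{hkrx}.

\smallskip
If the theorem is false, there are counterexamples $M_i$ of diameter $1$ with constants $\eps_i\to0$. Apply Lemma \ref{cov} with $\eps_i^{-1/4}$ as the unit of length, so that $\theta=\eps_i^{1/2}$. Then take $\eps_i^{-1/8}$ as the unit of length. Now $\diam M_i\to0$, and the manifolds $(X_i,\hat o_i)$ satisfy the hypotheses of (A) with $R_i=\eps_i^{-1/8}$. We drop the index $i$, assume it is large, and write $o(1)$ for quantities that tend to $0$ uniformly as $i\to\infty$.

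By Lemma \ref{cov}(3), for any $a,a'\in B(\hat o,100)$ in the same fibre of $\pi$ there is a Riemannian isometry $B(a,1000)\to B(a',1000)$ that sends $a$ to $a'$ and commutes with $\pi$. Call these \emph{deck maps}. A deck map is determined by its value at one point. Hence compositions of deck maps agree with deck maps on the smaller balls used below, and only the identity has a fixed point. Let $\Gamma$ be the finite set of deck maps $\gamma$ with $\gamma\hat o\in B(\hat o,10)$. The fibre $\pi^{-1}(o)$ is $o(1)$-dense in $B(\hat o,100)$.

Let $h:B(\hat o,100)\to\R^n$ be a Borel $o(1)$-approximation onto the Euclidean ball, with $h(\hat o)=0$. For each $\gamma\in\Gamma$ there is a Euclidean motion $\rho_\gamma$ with
\begin{equation}\label{almost}
h\circ\gamma=\rho_\gamma\circ h+o(1)\quad\text{on }B(\hat o,50).
\end{equation}
The motions $\rho_\gamma$ compose correctly only up to $o(1)$. We correct this by averaging submanifolds of a Hilbert space, an idea taken from Weinstein \cite{we} and Fefferman--Mitter--Narayanan \cite{fmn}.

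\begin{lem}\label{smooth}
There are a Riemannian metric $g'$ on $D=\{|z|<4\}\subset\R^n$, a continuous map $f:B(\hat o,1)\to D$, and $g'$-isometric embeddings $z\mapsto\gamma\cdot z$ of $\{z\in D:|\rho_\gamma z|<3\}$ into $D$, for $\gamma\in\Gamma$, such that:
\begin{enumerate}
\item $g'$ is $o(1)$-close to the Euclidean metric in every $C^m$, $f=h+o(1)$, and $\gamma\cdot z=\rho_\gamma z+o(1)$;
\item the identity acts trivially, and $\gamma\cdot(\gamma'\cdot z)=(\gamma\gamma')\cdot z$ and $f(\gamma x)=\gamma\cdot f(x)$ whenever both sides are defined.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a smooth even function $\chi$ supported in $(-1,1)$, normalized so that $\Psi_0(z)=\chi(|\cdot-z|)$ is an isometric immersion $\R^n\to L^2(\R^n)$. For $|z|<40$ define
$$\Psi(z)=\chi(|h(\cdot)-z|)\in L^2(X),$$
extended by zero outside $B(\hat o,100)$. By volume convergence, all inner products $\langle\partial^\alpha\Psi(z),\partial^{\alpha'}\Psi(z')\rangle$ converge uniformly to those of $\Psi_0$. Thus $\Psi$ has uniformly bounded derivatives of each order, its induced metric converges smoothly to the Euclidean one, and
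$$c_0\min\{1,|z-z'|\}\le\|\Psi(z)-\Psi(z')\|\le2|z-z'|$$
for some $c_0(n)>0$. Put $S=\Psi(\{|z|<20\})$. For a sufficiently small $\delta=\delta(n)<c_0/10$, the nearest point projection $P$ to $S$ is smooth, with uniformly bounded derivatives, on the $\delta$-neighbourhood $\mathcal U$ of $\Psi(\{|z|<5\})$. Let $Q(\xi)$ be the orthogonal projection onto $T_{P(\xi)}S$.

Deck maps act linearly and isometrically on functions supported in $B(\hat o,50)$, by $\gamma\xi=\xi\circ\gamma^{-1}$. By \eqref{almost}, $\gamma\Psi(z)=\Psi(\rho_\gamma z)+o(1)$ for $|z|<20$, together with all derivatives in $z$. The ball $\rho_\gamma\{|z|<20\}$ contains $\{|z|<9\}$. Hence the corresponding maps $P_\gamma,Q_\gamma$ for the submanifold $\gamma S$ are defined on $\mathcal U$, and they differ from $P,Q$ by $o(1)$ in every $C^m$.

Fix a smooth cutoff $\beta\ge0$ equal to $1$ on $[0,2\delta]$ and to $0$ on $[3\delta,\infty)$. On $\mathcal U$ put
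$$\beta_\gamma(\xi)=\beta(\|\xi-\gamma\Psi(0)\|),\qquad w_\gamma=\beta_\gamma\Big/\sum_{\gamma'\in\Gamma}\beta_{\gamma'} .$$
Suppose $\|\xi-\Psi(z)\|<\delta$ with $|z|<5$. Then $\beta_\gamma(\xi)=1$ if $|h(\gamma\hat o)-z|<\delta/3$, and $\beta_\gamma$ vanishes near $\xi$ if $|h(\gamma\hat o)-z|\ge1$. The deck maps show that all balls of radius $\delta/10$ centred at points of $\Gamma\hat o$ contain the same number of points of $\pi^{-1}(o)$. By a covering argument, the number of $\gamma$ with $|h(\gamma\hat o)-z|<1$ is therefore at most $C\sum_\gamma\beta_\gamma(\xi)$. It follows that $\sum_\gamma\|D^mw_\gamma\|\le C(n,m)$.

Let $\bar P=\sum w_\gamma P_\gamma$, and let $\bar Q$ be the spectral projection of $\sum w_\gamma Q_\gamma$ for the part of its spectrum near $1$. Then $\bar P-P$ and $\bar Q-Q$ are $o(1)$ in every $C^m$. Consider the equation
\begin{equation}\label{zero}
(1-\bar Q(\xi))(\xi-\bar P(\xi))=0,\qquad\xi\in\mathcal U .
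\end{equation}
Since $1-Q$ is injective on the range of $1-\bar Q$, applying $1-Q$ gives an equivalent equation. Write $\xi=\Psi(z)+\nu$ with $z\in D$, $\nu$ normal to $S$ and $\|\nu\|<\delta$. The equation then reads $\nu=e(z,\nu)$, where $e$ is normal to $S$ and is $o(1)$ in every $C^m$. By the contraction principle there is exactly one solution $\zeta(z)$ over each $z\in D$, and $\zeta-\Psi=o(1)$ in every $C^m$. Let $g'$ be the metric induced by $\zeta$.

A solution $\xi$ of \eqref{zero} lies in the closed linear span of the sets $\gamma S$, so it is supported in $B(\hat o,50)$. Suppose that $\gamma\in\Gamma$ and $\gamma\xi\in\mathcal U$. A deck map with nonzero weight at $\xi$ or at $\gamma\xi$ moves $\hat o$ by less than $7$, and so belongs to $\Gamma$. Thus $\gamma'\mapsto\gamma\gamma'$ matches the nonzero terms of our sums at $\xi$ with those at $\gamma\xi$, and $\gamma\xi$ also solves \eqref{zero}. For $|\rho_\gamma z|<3$ we may therefore define $\gamma\cdot z$ by $\zeta(\gamma\cdot z)=\gamma\zeta(z)$.

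Finally, $\Phi(x)=\chi(d(x,\cdot))$ depends continuously on $x\in B(\hat o,1)$, commutes with deck maps, and equals $\Psi(h(x))+o(1)$. Let $\zeta(f(x))$ be the point of $\zeta(D)$ nearest to $\Phi(x)$. Properties (1) and (2) follow from these definitions.
\end{proof}

\begin{lem}\label{free}
If $\gamma\in\Gamma$ and $\gamma\cdot z=z$ for some $|z|<2$, then $\gamma$ is the identity.
\end{lem}

\begin{proof}
Choose $x$ with $h(x)=z+o(1)$. The elements of $\Gamma$ fixing $z$ move $x$ by $o(1)$, and hence move $\hat o$ by less than $5$. So they form a finite group. If it is nontrivial, take a subgroup $H$ of prime order $\ell$.

For $0\le j\le2n+1$ put $r_j=4^{j-2n-1}$. The group $H$ acts freely on $U_j=H\cdot B(x,r_j)$, and $U_j\subset B(x,2r_j)$. By (A), each inclusion $U_j\to U_{j+1}$ is null-homotopic. Let $H$ act freely and linearly on the sphere $S^{2n+1}$, with an invariant cell structure. By induction on $j$, the $j$-skeleton maps equivariantly to $U_j$. Hence the classifying map $S^{2n+1}/H\to BH$ factors up to homotopy through the $n$-manifold $U_{2n+1}/H$. This is impossible, because that map is nonzero on $H_{2n+1}(\,\cdot\,;\mathbb Z/\ell)$.
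\end{proof}

We can now finish the proof. An element of $\Gamma$ that relates two points of $\{|z|<2\}$ moves $\hat o$ by less than $5$. So $z\sim\gamma\cdot z$ is an equivalence relation on this ball. Its graph is closed, since $\Gamma$ is finite. By Lemma \ref{free} the quotient $M'$ is a manifold, and $g'$ descends to it. As $\pi^{-1}(o)$ is $o(1)$-dense, every point is equivalent to one at distance $o(1)$ from the origin. Thus $M'$ is closed, its diameter and curvature are $o(1)$, and (B) applies to it. Two points of $B(\hat o,1)$ in the same fibre of $\pi$ are related by an element of $\Gamma$, so $f$ descends to a continuous map $M\to M'$.

Let $\sigma$ be a loop at $o$ of length less than $\iota/4$ whose lift from $\hat o$ is not closed. The lift ends at $\gamma\hat o$ for some nontrivial $\gamma\in\Gamma$. Its image under $f$ lies in $\{|z|<\iota/3\}$ and joins $f(\hat o)$ to the different point $\gamma\cdot f(\hat o)$. This image is homotopic, with fixed endpoints, to a nonconstant $g'$-geodesic of length less than $\iota$. By (B), the image of $\sigma$ in $M'$ is not null-homotopic. Hence neither is $\sigma$.

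It follows that homotopic paths from $o$ of length less than $\iota/8$ have lifts to $X$ with the same endpoint. Counting points over each $q\in M$, we get
$$\vol B(\tilde o,1)\ge\vol B(\hat o,\iota/8)\ge\tfrac12\,\omega_n(\iota/8)^n .$$
By (C), $M_i$ is diffeomorphic to an infranilmanifold for large $i$, contrary to its choice.
\hfill$\square$

\end{document}
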